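\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator\Mon{Mon}
\DeclareMathOperator\PSL{PSL}
\DeclareMathOperator\cl{cl}
\DeclareMathOperator\rk{rk}

\begin{document}

\title{Monodromy groups of indecomposable coverings of sublinear genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the monodromy groups of indecomposable coverings $X\to\mP^1$ of large degree $n$ and genus at most $cn$, where $c>0$ is an absolute constant, and give genus bounds of the correct order for the families that arise. It follows that the Neftin--Zieve classification in genus $g$ holds as soon as $n$ exceeds a constant multiple of $(g+1)^2$. In genus at most $n^{2/3-\eps}$ the proof does not use the classification of finite simple groups. In particular, it removes that classification from the proof of the Guralnick--Thompson conjecture.
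\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{Background}
Let $f:X\to\mP^1$ be a degree-$n$ covering of complex curves. Its monodromy group $\Mon(f)\le S_n$ is primitive exactly when $f$ is indecomposable, and it is usually $A_n$ or $S_n$. Which other primitive groups occur when the genus $g_X$ is small? This question goes back to Chisini, Ritt and Zariski. Guralnick and Thompson \cite{GT} conjectured that, for fixed genus, only finitely many simple groups besides cyclic and alternating ones are composition factors of monodromy groups. The proof was completed by Frohardt and Magaard \cite{FM}, following \cite{GT,Asch,Neu,LSa,GN,LSh} among others.

Neftin and Zieve \cite{NZ1,NZ2}, building on this work and on \cite{GS}, then found the groups themselves. For each $g$ there is an $N_g$ such that an indecomposable covering of genus $g$ and degree $n\ge N_g$ has monodromy group $A_n$ or $S_n$, or has Galois closure of genus at most $1$, or has one of the ramification types in two explicit tables. The tables concern $A_\ell$ and $S_\ell$ acting on pairs \cite[Theorem 1.2(2)]{NZ2}, and subgroups of $S_\ell\wr S_2$ acting on $\ell^2$ points \cite[Table 3.1]{NZ1}. We call the coverings in these tables \emph{tabulated}. They have genus at most $1$.

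Two questions remain. The first is how far the classification extends when the genus grows with the degree. For many types of primitive groups the genus is known to be at least a constant multiple of $n$; see \cite[\S3]{NZ2} and \cite{GMN}. For subgroups of $S_\ell\wr S_t$ of product type, however, the known lower bounds are of order $n^{1-1/t}$ \cite{GN,NZ1}. For general actions of $A_\ell$ and $S_\ell$, the bound in \cite[Theorem 1.2]{NZ2} is linear in $\ell$, which may be as small as $\log n$. It is suggested in \cite[\S1]{NZ1} that $N_g$ can nevertheless be taken quadratic in $g$.

The second question is whether the classification of finite simple groups (CFSG) is needed. The existing proofs run through the types in the Aschbacher--O'Nan--Scott theorem, and then through the families of simple groups.

\subsubsection*{Main results}
Let $\ell\ge5$, $1\le k<\ell/2$ and $t\ge1$. A \emph{Cameron group of type $(\ell,k,t)$} is a primitive group $A_\ell^t\le G\le S_\ell\wr S_t$ acting on the $n=\binom{\ell}{k}^t$ $t$-tuples of $k$-subsets of $\{1,\dots,\ell\}$. Thus $kt=1$ gives $A_n$ and $S_n$, and the tabulated coverings have $kt=2$.

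\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $n_0$ such that every indecomposable covering $f:X\to\mP^1$ of degree $n\ge n_0$ and genus $g_X\le cn$ satisfies one of the following:
\begin{enumerate}
\item the Galois closure of $f$ has genus at most $1$;
\item $\Mon(f)$ is a Cameron group of some type $(\ell,k,t)$, and $g_X+1\ge c\,nk/\ell$;
\item $f$ is tabulated.
\end{enumerate}
\end{thm}

Only the constant can be improved. Every type $(\ell,k,t)$ occurs with $g_X\le nk/(2\ell)$, and infinitely many groups $\PSL_2(p)$ occur with $g_X\le n/84+1$; see Section~\ref{sec:examples}. The coverings in (1) are classical. For large $n$ their groups lie in $C_p^i\rtimes C_j$ with $n=p^i$, $i\le2$ and $j\le6$ \cite[Proposition 9.5]{NZ2}. For $t\ge3$, Theorem~\ref{thm:main} contains the main theorem of \cite{NZ1}, with a constant independent of $t$.

Write $\mu(G)$ for the \emph{minimal degree} of $G$, the least number of points moved by a nontrivial element. A Cameron group has minimal degree of order $nk/\ell$. So the theorem says that, outside cases (1) and (3),
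\[
\mu(\Mon(f))\le C(g_X+1)
\]
for every indecomposable covering, with $C$ absolute.

CFSG enters Theorem~\ref{thm:main} at one point only, through the Liebeck--Saxl list of primitive groups with $\mu(G)<n/3$. The next theorem and its corollaries are proved without it. Call a covering \emph{hyperbolic} if its Galois closure has genus at least $2$.

\begin{thm}\label{thm:free}
For every $\eps>0$ there are $c>0$ and $n_0$ such that the following hold for every indecomposable hyperbolic covering $f:X\to\mP^1$ of degree $n\ge n_0$ with monodromy group $G$.
\begin{enumerate}
\item If $g_X\le cn$, then $\mu(G)\le\eps n$.
\item One has $\mu(G)\le n^{\eps}\max\{g_X,\sqrt n\}$.
\item If $g_X\le n^{2/3-\eps}$, then $G$ is a Cameron group with $kt\le2$.
\end{enumerate}
\end{thm}

The exponent $2/3$ is optimal, as the types with $kt=3$ show.

\begin{cor}\label{cor:quadratic}
One can take $N_g=C(g+1)^2$ for an absolute constant $C$.
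\end{cor}

This confirms the suggestion in \cite{NZ1}, where it is also noted that quadratic growth cannot be improved. The statement of the next corollary is the known theorem of \cite{FM}. To our knowledge it has not been proved before without CFSG.

\begin{cor}\label{cor:GT}
For each $g$, only finitely many simple groups that are neither cyclic nor alternating are composition factors of monodromy groups of coverings $X\to\mP^1$ with $g_X=g$.
\end{cor}

We do not rederive the tables. For $kt=2$, Theorem~\ref{thm:main} and Corollary~\ref{cor:quadratic} rely on \cite{NZ1,NZ2}. Our constants are not effective.

\subsubsection*{About the proof}
We organize primitive groups by their smallest subdegree rather than by their socle. The geometric input is Castelnuovo's inequality, which was brought into this subject in \cite{NZ2}. Applied to a component of a fiber power of $f$, it says the following. If $z$ lies in an orbit of size $o(n)$ of the stabilizer of $x_1,\dots,x_m$, then a power of a branch cycle that fixes the $x_j$ almost always fixes $z$.

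For $m=1$, a small subdegree thus forces the cycle lengths of each branch cycle to be nearly constant (Section~\ref{sec:castelnuovo}). This is a form of the almost Galois behavior that Neftin and Zieve exploit, following an idea of Do and Zieve. It produces an element of small support, with a loss equal to the diameter of an orbital graph. Section~\ref{sec:diameter} bounds this diameter using the Breuillard--Green--Tao theorem.

The heart of the paper is Section~\ref{sec:large}, where all subdegrees are proportional to $n$. This case includes the $2$-transitive groups and many actions of classical groups over small fields. Using all $m$, we show that every orbit of the stabilizer of boundedly many points is either bounded or proportional to $n$. The bounded orbits define a matroid, much as algebraic closure does in the structures studied in \cite{CH}. If the matroid is nontrivial, then elements with many fixed points behave like linear maps that differ from the identity in bounded rank, and the Riemann--Hurwitz formula bounds $n$. If it is trivial, then the group is highly transitive and we construct an element of small support.

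Section~\ref{sec:cliques} excludes subdegrees of intermediate size. The theorems are deduced in Sections~\ref{sec:free} and~\ref{sec:cameron}.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Monodromy}
Throughout, $f:X\to\mP^1$ has degree $n\ge2$ and genus $g=g_X$, and $G=\Mon(f)$ acts on the right on a set $\Omega$ of size $n$. We fix nontrivial branch cycles $\sigma_1,\dots,\sigma_r$, which generate $G$ and have product $1$. Probabilities and expectations over finite sets are uniform. The \emph{density} of $F\subseteq\Omega$ is $\abs F/n$.

Each $G$-orbit $O\subseteq\Omega^m$ corresponds to a covering $X_O\to\mP^1$ of degree $\abs O$, whose points over the $i$-th branch point are the cycles of $\sigma_i$ on $O$. For $\bar x\in\Omega^m$, let $u_i(\bar x)$ be the reciprocal of the length of the $\sigma_i$-cycle through $\bar x$. Then $\sigma_i$ has $\sum_{\bar x\in O}u_i(\bar x)$ cycles on $O$. In particular, the Riemann--Hurwitz formula for $f$ reads
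\begin{equation}\label{equ:RH}
\sum_{i=1}^r\bigl(1-\E_{x\in\Omega}\,u_i(x)\bigr)=2+\frac{2g-2}{n}.
\end{equation}
The covering is hyperbolic if and only if $\sum_i(1-1/\abs{\sigma_i})>2$, where $\abs{\sigma_i}$ is the order of $\sigma_i$. Recall that for integers $e_i\ge2$, the sum $\sum_{i=1}^r(1-1/e_i)$ never lies strictly between $2$ and $2+1/42$. If it is at most $2$, then $r\le2$, or the $e_i$ are $2,2,e$ in some order, or all $e_i\le6$.

\subsection{Orbitals}
An \emph{orbital} is a $G$-orbit on pairs of distinct points. The \emph{subdegree} of the orbital containing $(x,y)$ is $d(x,y)=\abs{y^{G_x}}=d(y,x)$. Write $d_{\min}$ and $d_{\max}$ for the least and greatest subdegrees. Each orbital is the edge set of an \emph{orbital graph}, which we regard as undirected. If $G$ is primitive, then these graphs are connected and every nontrivial normal subgroup is transitive. The diameter of an orbital graph is then at most the number of orbitals, hence at most $n/d_{\min}$. The following argument is due to Babai \cite{Bab}.

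\begin{lem}\label{lem:babai}
If all orbital graphs have diameter at most $D$, then $n-d_{\max}\le D\mu(G)$.
\end{lem}
\begin{proof}
Let $\Delta(x,y)$ be the number of points $z$ for which $x$ and $y$ lie in different $G_z$-orbits. This is a $G$-invariant pseudometric with average at least $n-d_{\max}$. If $\tau$ moves exactly $\mu(G)$ points, among them $x$, then $\Delta(x,x^\tau)\le\mu(G)$. The orbital graph of $(x,x^\tau)$ now shows that $\Delta\le D\mu(G)$ everywhere.
\end{proof}

\subsection{Quoted results}
Of the following five theorems, only the last depends on CFSG.

\begin{thm}[Bochert; see {\cite[Theorem 5.4A]{DM}}]\label{thm:bochert}
A $2$-transitive group of degree $n$ not containing $A_n$ has minimal degree at least $n/8$.
\end{thm}

A finite subset $A=A^{-1}\ni1$ of a group is a \emph{$K$-approximate group} if $A^2\subseteq YA$ for some $Y=Y^{-1}\subseteq A^3$ with $\abs Y\le K$.

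\begin{thm}[{\cite[Theorem 1.6]{BGT}}]\label{thm:BGT}
For every $K$ there is $K_1$ with the following property. If $A$ is a $K$-approximate group in a group $G$, then there are subgroups $H\trianglelefteq G_0\le G$ such that $H\subseteq A^4$, the quotient $G_0/H$ is nilpotent, and $A$ is covered by $K_1$ left cosets of $G_0$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{SW}}]\label{thm:SW}
There is a constant $C$ such that a primitive group of degree $n$ and order greater than $\exp(Cn^{1/3}\log^{7/3}n)$ is either $2$-transitive, or has exactly two orbitals, one of which is the edge set of the line graph of $K_\ell$ or of $K_{\ell,\ell}$ for some $\ell$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{NZ1}, \cite[Theorem 1.2]{NZ2}}]\label{thm:NZ}
There is $a>0$ such that, for large $\ell$, a covering whose monodromy group is a Cameron group of type $(\ell,2,1)$ or $(\ell,1,2)$ is either tabulated or has genus greater than $a\ell$.
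\end{thm}

\begin{thm}[{\cite[Theorem 2]{LSa}}]\label{thm:LS}
A primitive group of degree $n$ and minimal degree less than $n/3$ is a Cameron group.
\end{thm}

\section{Castelnuovo's inequality and the minimal degree}\label{sec:castelnuovo}

We measure how far $f$ is from having Galois ramification by the function
\[
w(x,y):=\E_{\gamma\in G}\sum_{i=1}^r\abs{u_i(x^\gamma)-u_i(y^\gamma)}.
\]
It is a $G$-invariant pseudometric on $\Omega$. Let $\bar w$ be its average over $\Omega^2$.

\begin{prop}\label{prop:w}
Suppose that $f$ is hyperbolic.
\begin{enumerate}
\item For $x\ne y$ one has $w(x,y)\le4(g+d(x,y))/n$.
\item One has $\mu(G)\le42(n\bar w+2g)$.
\item If any two points are joined by a chain of at most $D$ steps, each of subdegree at most $d$, then $\mu(G)\le252D(g+d)$.
\end{enumerate}
\end{prop}

The proof rests on the following lemma, which is needed for all $m$ in Section~\ref{sec:large}.

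\begin{lem}\label{lem:castelnuovo}
Let $m\ge1$, let $T\subseteq\Omega^{m+1}$ be a $G$-orbit, let $O$ be its projection to the first $m$ coordinates, and put $d:=\abs T/\abs O$. Then
\[
\sum_{i=1}^r\E_{(\bar x,z)\in T}\bigl(u_i(\bar x)-u_i(\bar x,z)\bigr)\le\frac{2(g+d)}{n}.
\]
Moreover, every difference $u_i(\bar x)-u_i(\bar x,z)$ is nonnegative.
\end{lem}
\begin{proof}
The cycle length of $(\bar x,z)$ is a multiple of that of $\bar x$, which gives the last assertion. Let $g_T$ and $g_O$ be the genera of $X_T$ and $X_O$. The curve $X_T$ maps to $X_O$ with degree $d$, and to $X$ with degree $d':=\abs T/n$. Its function field is the compositum of the two subfields, since $G_{\bar x,z}=G_{\bar x}\cap G_z$. Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti} gives $g_T\le dg_O+d'g+(d-1)(d'-1)$, that is,
\[
(2g_T-2)-d(2g_O-2)\le2d'(g+d-1).
\]
By the Riemann--Hurwitz formulas for $X_T\to\mP^1$ and $X_O\to\mP^1$, the left side equals $\sum_i\sum_{(\bar x,z)\in T}(u_i(\bar x)-u_i(\bar x,z))$. Divide by $\abs T$.
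\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:w}]
(1) We have $\abs{u_i(x)-u_i(y)}\le(u_i(x)-u_i(x,y))+(u_i(y)-u_i(x,y))$. Apply Lemma~\ref{lem:castelnuovo} to the orbitals of $(x,y)$ and $(y,x)$.

(2) We may assume that $\bar w+2g/n<1/42$. Choose $y\in\Omega$ with $\sum_i\E_x\abs{u_i(x)-u_i(y)}\le\bar w$, and put $e_i:=1/u_i(y)$. By \eqref{equ:RH}, $\sum_i(1-1/e_i)<2+1/42$, so this sum is at most $2$.

Suppose that $\sigma_i^{e_i}=1$ whenever $e_i\le6$. Then $e_i=\abs{\sigma_i}$ for these $i$, and in particular all $e_i\ge2$. Each of the possibilities listed after \eqref{equ:RH} then gives $\sum_i(1-1/\abs{\sigma_i})\le2$, contrary to hypothesis.

Hence $\sigma_i^{e_i}\ne1$ for some $i$ with $e_i\le6$. Every point $x$ moved by this element has $\abs{u_i(x)-1/e_i}\ge1/42$, so there are at most $42n\bar w$ such points.

(3) By (1) and the triangle inequality, $\bar w\le4D(g+d)/n$. Now apply (2).
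\end{proof}

Averaging over the translates of a path, as in (3), is a familiar way to prove expansion of edge-transitive graphs; compare \cite{BS}.

\section{Diameters of orbital graphs}\label{sec:diameter}

\begin{prop}\label{prop:diameter}
For every $\theta>0$ there is a constant $C$ such that, if $f$ is indecomposable and hyperbolic with $g\le n/C$, then every orbital graph of subdegree $d$ has diameter at most $C(n/d)^\theta$.
\end{prop}

The first step of the proof follows the treatment of Cayley graphs of large diameter in \cite{BT}.

\begin{proof}
Suppose that the diameter $D$ exceeds $C(n/d)^\theta$, where $C$ is large in terms of $\theta$. Then $n>D>C$.

{\bf Step I:} {\it $G$ has a nilpotent normal subgroup of index bounded in terms of $\theta$.}
Fix $x\in\Omega$, and let $S$ be the set of $\gamma\in G$ such that $x^\gamma$ is at distance at most $1$ from $x$. Then $S=S^{-1}\supseteq G_x$. For $j\ge1$, the set $S^j$ consists of the $\gamma$ for which this distance is at most $j$. Moreover $\abs G/\abs S\le n/d\le D^{1/\theta}$.

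The interval $[D^{1/4},D^{1/2}]$ contains at least $(\log_5D)/8$ powers of $5$. Hence one of them, say $R$, satisfies $\abs{S^{5R}}\le K\abs{S^R}$ with $K:=5^{8/\theta}$. Choose $Y\subseteq S^{4R}$ maximal such that the sets $yS^R$, $y\in Y$, are disjoint. Then $\abs Y\le K$ and $S^{4R}\subseteq YS^{2R}$. So $A:=S^{2R}$ is a $2K$-approximate group.

Take $H$, $G_0$ and $K_1$ from Theorem~\ref{thm:BGT}. The number of left cosets of a subgroup that meet $S^j$ increases strictly with $j$ until all cosets are met. As $2R\ge K_1$, it follows that $[G:G_0]\le K_1$. So the normal core $N$ of $G_0$ has index at most $K_2:=K_1!$, and each coset of $N$ meets $S^{K_2}$.

The subgroup $H\cap N$ is normal in $N$. It therefore has at most $K_2$ conjugates in $G$, all normal in $N$ and all contained in $S^{8R+2K_2}$. Their product is a normal subgroup of $G$ contained in $S^j$, where $j=K_2(8R+2K_2)<D$. This subgroup is intransitive, hence trivial. Thus $N$ embeds in $G_0/H$ and is nilpotent.

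{\bf Step II:} {\it $f$ is not hyperbolic.}
Since $n>K_2$, we have $N\ne1$. The center of $N$ is a nontrivial abelian normal subgroup of $G$. It is therefore regular and self-centralizing, and so equals $N$. Hence $N\cong\mathbb F_p^a$, and $G_x$ is an irreducible linear group of order at most $K_2$. It follows that $a\le K_2$ and $p\ge n^{1/K_2}$.

A nontrivial affine transformation fixes at most $n/p$ points, so the orbit counting lemma gives $\E u_i\le1/\abs{\sigma_i}+1/p$. By \eqref{equ:RH},
\[
\sum_{i=1}^r\Bigl(1-\frac1{\abs{\sigma_i}}-\frac1p\Bigr)\le2+\frac2C .
\]
As $C$ and $p$ are large, this gives first $r\le6$ and then $\sum_i(1-1/\abs{\sigma_i})<2+1/42$, a contradiction.
\end{proof}

\section{Coverings with large subdegrees}\label{sec:large}

\begin{prop}\label{prop:large}
Fix $c>0$. There is no sequence of indecomposable hyperbolic coverings with $n\to\infty$, $g=o(n)$, $d_{\min}\ge cn$ and $G\not\supseteq A_n$.
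\end{prop}

We first prove two lemmas on permutation groups.

\subsection{Equidistribution on orbits}

\begin{lem}\label{lem:mixing}
Let $G$ be primitive with $d_{\min}\ge cn$, and put $\eta:=(c(n^c-1))^{-1/2}$.
\begin{enumerate}
\item Let $O\subseteq\Omega^m$ be an orbit, let $T\subseteq O\times\Omega$ be a nonempty $G$-invariant set, and put $d:=\abs T/\abs O$. If $O_1\subseteq O$, and $F\subseteq\Omega$ has density $\alpha$, then
\[
\Bigl\lvert\Pr_{(\bar x,z)\in T}(\bar x\in O_1,\ z\in F)-\alpha\Pr_{\bar x\in O}(\bar x\in O_1)\Bigr\rvert\le(1/d+\eta)^{1/2}.
\]
\item Fix $m$ and $\beta>0$. If $O\subseteq\Omega^m$ is an orbit with $\abs O\ge\beta n^m$, and $F_1,\dots,F_m\subseteq\Omega$ have densities $\alpha_1,\dots,\alpha_m$, then
\[
\Pr_{\bar x\in O}(x_j\in F_j\text{ for all }j)=\alpha_1\cdots\alpha_m+o(1).
\]
Moreover, for all but $o(n)$ points $b$, the probability that $x_j\in F_j$ for all $j\ge2$, given $x_1=b$, is $\alpha_2\cdots\alpha_m+o(1)$. The error terms depend only on $n,c,m,\beta$.
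\end{enumerate}
\end{lem}
\begin{proof}
We begin by showing that a nonzero $G$-invariant space $U$ of real functions on $\Omega$ with mean zero has dimension at least $n^c-1$. This is the absolute bound of \cite{DGS}. Let $v_x\in U$ be the orthogonal projection of the indicator function of $x$. The $v_x$ span $U$ and have sum zero, so they are not all equal. By primitivity they are distinct. The inner products $\langle v_x,v_y\rangle$ with $x\ne y$ form a set $J$ of size at most $1/c$, which does not contain $\langle v_x,v_x\rangle$. The polynomial $\prod_{a\in J}(\langle v_x,v\rangle-a)$ on $U$ vanishes at $v=v_y$ exactly when $y\ne x$. These $n$ polynomials are therefore linearly independent, and $n\le(\dim U+1)^{1/c}$.

(1) Choose $\bar x\in O$ at random, and then choose $z$ and $z'$ independently in the fiber of $T$ over $\bar x$. Each of $z,z'$ is uniform on $\Omega$. Let $Q(z,z')$ be the conditional probability of $z'$ given $z$. The matrix $Q$ is symmetric, stochastic and $G$-invariant, and its diagonal entries are $1/d$. Its other entries are constant on orbitals, so they are at most $1/(cn)$. Hence
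\[
\operatorname{tr}\bigl((Q-I/d)^2\bigr)=\sum_{z\ne z'}Q(z,z')^2\le1/c.
\]
Each eigenvalue of $Q$ on the functions of mean zero has multiplicity at least $n^c-1$, and is therefore at most $1/d+\eta$. For $\varphi:=1_F-\alpha$ we obtain
\[
\E_{\bar x}\bigl(\E[\varphi(z)\mid\bar x]\bigr)^2=\E\,\varphi(z)\varphi(z')\le1/d+\eta.
\]
Now (1) follows from the Cauchy--Schwarz inequality.

(2) The projection of $O$ to the first $m-1$ coordinates has size at least $\beta n^{m-1}$, and the fibers have size at least $\beta n$. So the first assertion follows from (1) by induction on $m$. For the second, take for $F_1$ the set of points $b$ at which the conditional probability is too large, and then the set at which it is too small.
\end{proof}

\subsection{Highly transitive groups}
The next lemma is in the spirit of Manning's bounds for the minimal degree \cite{Man}.

\begin{lem}\label{lem:manning}
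For all $\alpha,\delta\in(0,1)$ there is $m$ with the following property. If $n$ is large and $G$ is an $m$-transitive group containing a nontrivial element that fixes at least $\alpha n$ points, then $\mu(G)<\delta n$.
\end{lem}
\begin{proof}
Suppose that $\mu(G)\ge\delta n$, and let $\tau\ne1$ have fixed set $F$ with $\abs F\ge\alpha n$. Choose $x,y$ such that $x,x^\tau,y,y^\tau$ are distinct. Let $\gamma\in G$ be random, subject to sending $(x,x^\tau,y,y^\tau)$ to $(x^\tau,y,y^\tau,x)$. Then $\tau\tau^\gamma$ swaps $x$ and $y$, so it has even order. By $5$-transitivity, $\E\abs{F\cap F^\gamma}\ge\alpha^2n$. For a suitable $\gamma$, some power of $\tau\tau^\gamma$ is therefore an involution $a$ that fixes at least $\alpha^2n$ points.

Choose $h$ with $8(1-\alpha^2)^h<\delta/2$, choose a prime $q\ge4h$, and put $m:=q+2h$. Pick a set $V=\{v_1,\dots,v_q\}$ of $q$ points such that $a$ fixes $v_1$ and swaps $v_{2j}$ with $v_{2j+1}$ for each $j$. Now let $\gamma\in G$ be random, subject to $v_j^\gamma=v_{q+1-j}$ for all $j$, and put $a':=a^\gamma$. Then $aa'$ induces a $q$-cycle on $V$.

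The $2$-cycles of $a$ and $a'$ form a graph on $\Omega\setminus V$ whose components are alternating paths and cycles. Consider the sequences $x_1,\dots,x_{2h}$ of distinct points outside $V$ such that $a'$ swaps each pair $x_{2j-1},x_{2j}$ and $a$ swaps each pair $x_{2j},x_{2j+1}$. At most $n^{h+1}$ sequences satisfy the conditions on $a$. By $m$-transitivity, each of them satisfies the conditions on $a'$ with probability at most $((1-\alpha^2)n)^h/(n-m)^{2h}$. So for some $\gamma$ there are at most $2(1-\alpha^2)^hn$ such sequences.

A component with $s\ge4h$ points contains at least $(s-2h)/2\ge s/4$ of these sequences. Hence at most $\delta n/2$ points outside $V$ lie in components of size at least $4h$. The element $(aa')^{(4h-1)!}$ fixes all other points outside $V$, and it is nontrivial on $V$. It moves at most $q+\delta n/2<\delta n$ points, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:large}}
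Suppose that such a sequence exists. We pass to subsequences freely. The words \emph{constant} and \emph{bounded} refer to the sequence, and each assertion is made for large $n$. \emph{Almost all} points means all but $o(n)$ points. An orbit in $\Omega^m$ is \emph{dense} if its size is at least a positive constant times $n^m$.

There is a constant $\delta>0$ with $\mu(G)\ge\delta n$. If $G$ is $2$-transitive, this is Theorem~\ref{thm:bochert}. Otherwise $n-d_{\max}\ge cn$ and the orbital graphs have diameter at most $1/c$, so Lemma~\ref{lem:babai} applies.

\smallskip
{\bf Step I:} {\it A transitive subgroup is generated by boundedly many elements with many fixed points.}
Each summand in \eqref{equ:RH} is at least $\delta/2$, so we may assume that $r$ is constant. We may also assume that, for all $i$ and $j$, the density of the set of points in $\sigma_i$-cycles of length $j$ tends to a limit $p_i(j)$. Let $e_i$ be the least $j$ with $p_i(j)>0$, and put $e_i:=\infty$ if there is none. Then $\E u_i\to\sum_jp_i(j)/j\le1/e_i$. So \eqref{equ:RH} gives $\sum_i(1-1/e_i)\le2$.

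If equality held, then $p_i(e_i)=1$ for every finite $e_i$. The element $\sigma_i^{e_i}$ would move $o(n)$ points, and hence be trivial. This would give $\sum_i(1-1/\abs{\sigma_i})\le2$, which is false. Thus $\sum_i(1-1/e_i)<2$.

Let $\Gamma:=\langle s_1,\dots,s_r\mid s_1\cdots s_r=1\rangle$, and let $\Gamma_1$ be the normal closure of the elements $s_i^{e_i}$ with $e_i$ finite. By the strict inequality, $\Gamma/\Gamma_1$ is cyclic, dihedral or polyhedral, and is finite. So $\Gamma_1$ is finitely generated, and hence is generated by finitely many conjugates of the $s_i^{e_i}$. Let $\tau_1,\dots,\tau_p$ be their images under the surjection $\Gamma\to G$, $s_i\mapsto\sigma_i$. The fixed set of each $\tau_j$ has density bounded away from $0$. The group $N:=\langle\tau_1,\dots,\tau_p\rangle$ is normal of bounded index in $G$. It is therefore nontrivial, and so transitive.

In particular, we may fix $i$ such that $e:=e_i$ is finite and $\tau:=\sigma_i^e\ne1$. Let $F$ be the fixed set of $\tau$. Its density tends to $\alpha:=p_i(e)$, and $0<\alpha\le1-\delta$.

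\smallskip
{\bf Step II:} {\it For every $m$ there are constants $K_m\ge1$ and $\kappa_m>0$ such that, for all $\bar x\in\Omega^m$, the $G_{\bar x}$-orbits of size at most $\kappa_mn$ contain at most $K_m$ points altogether.}
We use induction on $m$, keeping $K_m$ nondecreasing and $\kappa_m$ nonincreasing. The case $m=0$ is trivial.

Suppose first that some $x_j$ has an orbit of size at most $\kappa_{j-1}n$ under the stabilizer of $x_1,\dots,x_{j-1}$. Let $\bar x'$ be obtained by deleting $x_j$. Then $[G_{\bar x'}:G_{\bar x}]\le K_{m-1}$. So every $G_{\bar x}$-orbit of size at most $\kappa_{m-1}n/K_{m-1}$ lies in a $G_{\bar x'}$-orbit of size at most $\kappa_{m-1}n$, and the induction hypothesis applies.

Otherwise the orbit $O$ of $\bar x$ has size at least $\kappa_0\cdots\kappa_{m-1}n^m$. Put $\kappa:=\alpha^m(1-\alpha)/(16e)$. Let $T$ be the union of those $G$-orbits in $O\times\Omega$ whose fibers over $O$ have size at most $\kappa n$. We must bound $d:=\abs T/\abs O$.

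If $\bar y\in F^m$ and $z\notin F$, then the $\sigma_i$-cycle of $\bar y$ has length dividing $e$, while that of $(\bar y,z)$ is at least twice as long. So $u_i(\bar y)-u_i(\bar y,z)\ge1/(2e)$. Applying Lemma~\ref{lem:castelnuovo} to each orbit in $T$ gives
\[
\Pr_{(\bar y,z)\in T}(\bar y\in F^m,\ z\notin F)\le\frac{4e(g+\kappa n)}{n}=\frac{\alpha^m(1-\alpha)}{4}+o(1).
\]
On the other hand, $\Pr_{\bar y\in O}(\bar y\in F^m)=\alpha^m+o(1)$ by Lemma~\ref{lem:mixing}(2). Lemma~\ref{lem:mixing}(1), applied to $O\cap F^m$ and $\Omega\setminus F$, now yields
\[
\tfrac34\alpha^m(1-\alpha)-o(1)\le(1/d+\eta)^{1/2}.
\]
Since $\eta\to0$, this bounds $d$, uniformly in $\bar x$.

\smallskip
{\bf Step III:} {\it The matroid.}
For a set $A\subseteq\Omega$ of bounded size, let $G_A$ be its pointwise stabilizer. Let $\cl(A)$ be the union of the $G_A$-orbits of size at most $\sqrt n$. By Step II, $\abs{\cl(A)}\le K_{\abs A}$, and all other orbits have size greater than $\kappa_{\abs A}n$.

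Adding the points of $A$ one at a time, we see that $[G:G_A]$ lies between two positive constant multiples of $n^{\rk(A)}$, for a unique integer $\rk(A)$. Adding a point $z$ leaves the rank unchanged if $z\in\cl(A)$, and increases it by $1$ otherwise. Since $G_AG_B\subseteq G_{A\cap B}$, we have $\abs{G_A}\abs{G_B}\le\abs{G_{A\cup B}}\abs{G_{A\cap B}}$, and so
\begin{equation}\label{equ:submodular}
\rk(A\cup B)+\rk(A\cap B)\le\rk(A)+\rk(B).
\end{equation}
If $B\subseteq\cl(A)$, then $G_{A\cup B}$ has bounded index in $G_A$, so $\cl(B)\subseteq\cl(A)$. Also $\cl(A^\gamma)=\cl(A)^\gamma$ for $\gamma\in G$. We write $\cl(A,b)$ for $\cl(A\cup\{b\})$, and similarly for tuples and for ranks.

\smallskip
{\bf Step IV:} {\it For every fixed $m$ and large $n$, every set of $m$ points has rank $m$.}
Suppose not, and let $m$ be minimal such that, for infinitely many terms of the sequence, some set of $m+1$ points has rank at most $m$. We pass to these terms. As $d_{\min}\ge cn$, we have $m\ge2$. Let $T\subseteq\Omega^{m+1}$ be the orbit of an ordering of such a set. By minimality, the projection of $T$ to any $m$ or fewer coordinates is a dense orbit. Moreover, each entry of a tuple in $T$ lies in the closure of the other entries.

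We claim the following.
\begin{equation}\label{equ:claim}
\parbox{0.82\textwidth}{If the fixed set $F'$ of $\gamma\in G$ has density bounded away from $0$, then there is a set $C$ of bounded size such that $b^\gamma\in\cl(C,b)$ for almost all $b$.}
\end{equation}

We first obtain this for most $b$. Write the tuples of $T$ as $(b,a,y_1,\dots,y_{m-1})$. Apply Lemma~\ref{lem:mixing}(2) to the projection that omits $a$. It shows that, for almost all $b$, a positive constant proportion of the tuples starting with $b$ have all $y_j$ in $F'$. For such a tuple,
\[
b^\gamma\in\cl(a^\gamma,y_1,\dots,y_{m-1})\qquad\text{and}\qquad y_{m-1}\in\cl(b,a,y_1,\dots,y_{m-2}).
\]
Hence $b^\gamma\in\cl(b,\bar v,\bar v^\gamma)$, where $\bar v:=(a,y_1,\dots,y_{m-2})$.

Given $b$, each $\bar v$ arises from at most $K_m$ tuples. So there is a constant $c_1>0$ such that, for almost all $b$, at least $c_1n^{m-1}$ tuples $\bar v\in\Omega^{m-1}$ satisfy $b^\gamma\in\cl(b,\bar v,\bar v^\gamma)$. Take $h$ with $(1-c_1)^h<1/(8m)$, and choose $\bar v_1,\dots,\bar v_h$ independently at random. Let $C$ consist of the entries of all $\bar v_j$ and $\bar v_j^\gamma$. For some choice, the set
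\[
U:=\{b\in\Omega: b^\gamma\in\cl(C,b)\}
\]
has density at least $1-1/(4m)$.

Next we show that $U$ contains almost all points. Apply Lemma~\ref{lem:mixing}(2) to the projections of $T$ to two coordinates. For almost all $b$, each of the $m$ entries of $\bar z$ in a random $(b,\bar z)\in T$ lies outside $U$ with probability at most $1/(4m)+o(1)$. So at least half of these tuples have $\bar z\in U^m$. Fix such a point $b$.

The first $m-1$ entries of these tuples $\bar z$ range over a positive proportion of $\Omega^{m-1}$. For a bounded set $A$, only $O(n^{m-2})$ elements of $\Omega^{m-1}$ fail to raise the rank of $A$ by $m-1$. Put $R:=\rk(C,b)$. We can thus choose $\bar z$, and then $\bar z'$, in $U^m$ with $(b,\bar z),(b,\bar z')\in T$ and
\[
\rk(C,b,\bar z)=\rk(C,b,\bar z')=R+m-1,\qquad\rk(C,b,\bar z,\bar z')=R+2(m-1).
\]
Since $b\in\cl(\bar z)$ and $\bar z\in U^m$, we have $b^\gamma\in\cl(\bar z^\gamma)\subseteq\cl(C,\bar z)$. The same holds for $\bar z'$. So adjoining $b^\gamma$ changes none of the three ranks. Applying \eqref{equ:submodular} to $C\cup\{b,b^\gamma\}\cup\bar z$ and $C\cup\{b,b^\gamma\}\cup\bar z'$ gives $\rk(C,b,b^\gamma)\le R$. Thus $b\in U$, which proves \eqref{equ:claim}.

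Now apply \eqref{equ:claim} to $\tau_1,\dots,\tau_p$. We obtain a bounded set $C$, and a set $B$ of size $o(n)$, such that $z^{\tau_j}\in\cl(C,z)$ for all $j$ and all $z\notin B$. Put $K:=K_{\abs C+1}$. For a point $b$, let $V_s$ be the set of its images under products of at most $s$ of the $\tau_j$. There are boundedly many such products with $s\le K$, so we can choose $b$ with $V_K\cap B=\emptyset$.

By induction on $s$, we have $V_s\subseteq\cl(C,b)$ for all $s\le K+1$. Since $\abs{\cl(C,b)}\le K$, it follows that $V_s=V_{s+1}$ for some $s\le K$. Then $V_s$ is an $N$-orbit of size at most $K$. This contradicts the transitivity of $N$.

\smallskip
{\bf Step V:} {\it For every fixed $m$ and large $n$, the group $G$ is $m$-transitive.}
Suppose that, for infinitely many terms, $G$ is $j$-transitive but not $(j+1)$-transitive, where $j\ge1$. Let $\bar z$ be a $j$-tuple of distinct points. By Step IV, $\cl(\bar z)$ consists of the entries of $\bar z$. So $G_{\bar z}$ has between $2$ and $1/\kappa_j$ orbits on the remaining points, and their densities $\alpha_s$ satisfy $\sum_s\alpha_s^2\le1-\kappa_j$.

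Choose $h$ with $(1-\kappa_j)^h<\alpha^j$. Choose points $x_1,\dots,x_h$ such that $\bar x:=(x_1,x_1^\tau,\dots,x_h,x_h^\tau)$ has distinct entries. By Step IV, the orbit $O$ of $\bar x$ is dense. Say that $\bar z$ \emph{pairs} a tuple $(y_1,y_1',\dots,y_h,y_h')\in O$ if $y_l$ and $y_l'$ lie in the same $G_{\bar z}$-orbit for every $l$. By Lemma~\ref{lem:mixing}(2), the proportion of $O$ paired by a given $\bar z$ is
\[
\Bigl(\sum_s\alpha_s^2\Bigr)^h+o(1)\le(1-\kappa_j)^h+o(1).
\]
Since $G$ is transitive on $O$, the same bound holds for the proportion of tuples $\bar z$ that pair $\bar x$. But every $\bar z$ with entries in $F$ pairs $\bar x$, because then $\tau\in G_{\bar z}$. These tuples have proportion $\alpha^j+o(1)$, contrary to the choice of $h$.

\smallskip
By Step V, Lemma~\ref{lem:manning} applies to $\tau$ and gives $\mu(G)<\delta n$. This contradiction completes the proof. \qed

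\section{Subdegrees of intermediate size}\label{sec:cliques}

The following proposition shows that if the minimal degree is not much larger than $d_{\min}$, then $d_{\min}$ is close to $n$ or is not much larger than $\sqrt n$. We construct a geometry of cliques, as in \cite{Met,SW}.

\begin{prop}\label{prop:cliques}
Let $G$ be primitive, put $d:=d_{\min}$, and let $P\ge1$. Suppose that all orbital graphs have diameter at most $P$, that $\mu(G)\le Pd$, and that $M:=n/d>2^{11}P^{10}$. Then $d^2\le2^{14}P^5n$.
\end{prop}
\begin{proof}
We may assume that $d\ge32P$. By Lemma~\ref{lem:babai}, $\rho:=n-d_{\max}\le P^2d<n/2$. So a unique orbital has subdegree $d_{\max}$, and it is symmetric. Since $d<d_{\max}$, we also have $\rho>d$.

Call $x$ and $y$ \emph{adjacent} if $(x,y)$ is not in this orbital; in particular, each point is adjacent to itself. The set $\cN(x)$ of points adjacent to $x$ has size $\rho$. All nonadjacent pairs have the same number $\nu$ of common neighbors. Counting paths of length two gives $\nu d_{\max}\le\rho^2$, so
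\[
\nu\le2P^4d/M.
\]

{\bf Step I:} {\it The maximum $\lambda$ of $\abs{\cN(x)\cap\cN(y)}$ over $x\ne y$ is at least $d/(8P)$.}
We may assume that $\lambda\le\rho/2$. Let $S$ be the support of an element $\tau$ that moves $\mu:=\mu(G)$ points. For $x\in S$, the fixed points of $\tau$ in $\cN(x)$ also lie in $\cN(x^\tau)$. So $\abs{\cN(x)\cap S}\ge\rho/2$, and
\[
\frac{\mu\rho^2}4\le\sum_{z\in S}\abs{\cN(z)\cap S}^2=\sum_{x,y\in S}\abs{\cN(x)\cap\cN(y)\cap S}\le\mu\rho+\mu^2\lambda.
\]
As $\rho\ge8$, this gives $\lambda\ge\rho^2/(8\mu)\ge d/(8P)$. In particular $\lambda>3\nu$.

{\bf Step II:} {\it There is a clique of size at least $d/(16P)$.}
Choose $x\ne y$ such that $B:=\cN(x)\cap\cN(y)$ has size $\lambda$. There are at most $\rho^2\nu$ triples $(y',z,z')$ in which $z,z'\in\cN(x)\cap\cN(y')$ are nonadjacent. The $G_x$-orbit of $y$ has at least $d$ elements. So the number of ordered nonadjacent pairs in $B$ is at most
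\[
\rho^2\nu/d\le2P^8d^2/M\le\lambda^2/6.
\]
Hence at least $\lambda/2$ points of $B$ are adjacent to at least $2\lambda/3$ points of $B$. Any two of these have at least $\lambda/3>\nu$ common neighbors, and so are adjacent.

{\bf Step III:} {\it Counting cliques.}
Let $L$ be a maximal clique of size $q\ge d/(16P)\ge2$, and let $\cL$ be its $G$-orbit. Let $s$ be the number of members of $\cL$ through a point. The union of two distinct members contains a nonadjacent pair, so they meet in at most $\nu$ points.

Put $j:=\lfloor2\rho/q\rfloor+1\le33P^3$, so that $j\nu\le q$. If $s\ge j$, then $j$ members through a point $x$ would cover at least $jq-j^2\nu/2\ge jq/2>\rho$ points of $\cN(x)$, which is impossible. Thus $s\le32P^3$.

The points $y\ne x$ that lie on two members through $x$ form a $G_x$-invariant set of size at most $s^2\nu<d$. This set must be empty. So distinct members of $\cL$ meet in at most one point. Furthermore $s\ge2$, since otherwise $\cL$ would be a nontrivial block system.

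Finally, count the pairs $(y,z)$ with $y\in L$ and $z\notin L$ that lie on a common member of $\cL$. Each $y$ occurs at least $q-1$ times, and each $z$ at most $s$ times. So $q(q-1)\le sn$, and $d^2\le2^9P^2q(q-1)\le2^{14}P^5n$.
\end{proof}

\section{Proof of Theorem \ref{thm:free} and its corollaries}\label{sec:free}

\begin{proof}[Proof of Theorem \ref{thm:free}]
(1) Suppose that there is a sequence of indecomposable hyperbolic coverings with $n\to\infty$, $g=o(n)$ and $\mu(G)>\eps n$. By Proposition~\ref{prop:w}(2), $\bar w\ge\eps/50$ for large $n$. Let $C$ be the constant of Proposition~\ref{prop:diameter} for $\theta=1/2$. For $x\ne y$ and $d=d(x,y)$, the triangle inequality and Proposition~\ref{prop:w}(1) give
\begin{equation}\label{equ:gap}
\frac\eps{50}\le\bar w\le C\Bigl(\frac nd\Bigr)^{1/2}w(x,y)\le4C\Bigl(\frac gn\Bigl(\frac nd\Bigr)^{1/2}+\Bigl(\frac dn\Bigr)^{1/2}\Bigr).
\end{equation}
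Put $c:=(\eps/(400C))^2$. It follows that either $d/n\ge c$, or $d/n\le(g/n)^2/c=o(1)$.

Call $x$ and $y$ \emph{close} if they are equal or the second alternative holds. On close pairs, $w=o(1)$ uniformly, by Proposition~\ref{prop:w}(1). On all other pairs, $w\ge\eps\sqrt c/(50C)$ by \eqref{equ:gap}. For large $n$, closeness is therefore a $G$-invariant equivalence relation. Not all pairs are close, because $\bar w\ge\eps/50$. By primitivity, only equal points are close. Thus $d_{\min}\ge cn$. Also $G\not\supseteq A_n$, as $\mu(G)>3$. This contradicts Proposition~\ref{prop:large}.

(2) Suppose that there is a sequence with $n\to\infty$ and $\mu(G)>n^\eps\max\{g,\sqrt n\}$. Then $g<n^{1-\eps}$ and $G\not\supseteq A_n$. Put $d:=d_{\min}$ and $M:=n/d$. Proposition~\ref{prop:large} shows that $M\to\infty$. By Proposition~\ref{prop:diameter}, the greatest diameter $D$ of an orbital graph is $M^{o(1)}$, and hence so is $P:=504D$.

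Proposition~\ref{prop:w}(3) gives $\mu(G)\le P\max\{g,d\}$. Since $P\le n^{o(1)}$ and $\mu(G)>n^\eps g$, this forces $\mu(G)\le Pd$ for large $n$. Proposition~\ref{prop:cliques} now gives $d\le n^{1/2+o(1)}$. Hence $\mu(G)\le n^{1/2+o(1)}$, a contradiction.

(3) We may assume that $\eps\le1/6$. By (2), some $\tau\ne1$ moves $\mu\le n^{2/3-\eps/2}$ points. Choose conjugates of $\tau$ successively, each moving a point that is fixed by all the earlier ones. This can be done at least $n/\mu$ times, and each step enlarges the subgroup generated. So $\abs G\ge2^{n/\mu}$, and Theorem~\ref{thm:SW} applies for large $n$. If $G$ is $2$-transitive, then $G\supseteq A_n$ by Theorem~\ref{thm:bochert}.

Suppose that one orbital is the edge set of the line graph of $K_\ell$. Then $G\le S_\ell$, and transitivity on this orbital means that $G$ is $3$-transitive on the $\ell$ letters. A permutation that moves $j$ letters moves at least $j(\ell-2)/2$ pairs. So $\tau$ moves $o(\ell)$ letters, and $G\supseteq A_\ell$ by Theorem~\ref{thm:bochert}.

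Suppose that one orbital is the edge set of the line graph of $K_{\ell,\ell}$. Then $G\le S_\ell\wr S_2$. The subgroup $K:=G\cap S_\ell^2$ has index $2$, so it is transitive on $\Omega$. Its two projections to $S_\ell$ are conjugate, and they are $2$-transitive because $G$ is transitive on the orbital. Elements outside $K$ fix at most $\ell$ points, so $\tau\in K$. A nontrivial component of $\tau$ moves at most $\mu/\ell=o(\ell)$ letters. Hence both projections contain $A_\ell$. By Goursat's lemma, either $K\supseteq A_\ell^2$, or $K\subseteq\{(a,a^v):a\in S_\ell\}$ for some $v\in S_\ell$. The latter group is intransitive on $\Omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quadratic}]
Let $f$ be indecomposable and hyperbolic with $n\ge C(g+1)^2$, where $C$ is large. By Theorem~\ref{thm:free}(3) with $\eps=1/6$, the group $G$ is a Cameron group with $kt\le2$. If $kt=2$, then $\ell\ge\sqrt n\ge\sqrt C(g+1)$. So $f$ is tabulated, by Theorem~\ref{thm:NZ}.
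\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GT}]
Write the covering as a composite of indecomposable coverings $X'\to Y'$, all with $g_{X'}\le g$. Each composition factor of its monodromy group is a composition factor for one of these coverings. Indeed, the kernel of the action on a block system is a subdirect product of copies of a normal subgroup of the group induced on a block. So it suffices to treat an indecomposable covering $X'\to Y'$ whose degree $n$ is large in terms of $g$. The Riemann--Hurwitz formula then gives $g_{Y'}\le1$.

Suppose that $g_{Y'}=1$. Either the covering is unramified, and its monodromy group is abelian, or a branch cycle moves at most $4g$ points. In the latter case the group contains $A_n$, by Jordan's theorem \cite[Theorem 3.3D]{DM}.

Suppose that $g_{Y'}=0$. If the Galois closure has genus at most $1$, then the group is solvable or is $A_5$. Otherwise, by Theorem~\ref{thm:free}(3), its composition factors are alternating or of order $2$.
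\end{proof}

\section{Cameron groups: proof of Theorem \ref{thm:main}}\label{sec:cameron}

\begin{prop}\label{prop:cameron}
There are absolute constants $c>0$ and $n_0$ with the following property. If $f$ is hyperbolic of degree $n\ge n_0$, and $G$ is a Cameron group of type $(\ell,k,t)$ with $kt\ge3$, then $g\ge c\,nk/\ell$.
\end{prop}
\begin{proof}
Put $m:=kt$ and $\lambda:=\ell/k>2$. Then $n\ge\lambda^m$, so $\lambda\le n^{1/3}$. The group $G$ acts faithfully on the disjoint union of $t$ copies of $\{1,\dots,\ell\}$, a set of $m\lambda$ letters. We regard the points of $\Omega$ as $m$-subsets of this set.

If an element of $G$ sends a letter $a$ to a letter $b\ne a$, then it moves every point that contains $a$ but not $b$. These points have density at least $\lambda^{-1}(1-\lambda^{-1})$. A $3$-cycle moves at most $3n/\lambda$ points. Therefore
\[
\frac n{2\lambda}\le\mu(G)\le\frac{3n}\lambda .
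\]

Put $j:=\max\{1,\lfloor m/100\rfloor\}$. Any two points are joined by a chain of at most $200$ steps, each of which replaces at most $j$ letters. As $G$ preserves $\abs{x\setminus y}$, a step that replaces $i$ letters has subdegree at most $\binom mi\binom{m\lambda}i$. If $m<200$, then $i=1$ and this is at most $4\cdot10^4\lambda$. If $m\ge200$, then $i\le m/100$ and it is at most
\[
(3m/i)^i(3m\lambda/i)^i\le(9\cdot10^4\lambda)^{m/100}\le\lambda^{18m/100}\le n^{1/3}.
\]
Proposition~\ref{prop:w}(3) now gives
\[
\frac n{2\lambda}\le252\cdot200\,\bigl(g+4\cdot10^4n^{1/3}\bigr).
\]
Since $n/\lambda\ge n^{2/3}$, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $f$ is hyperbolic. If $c$ is small and $n$ is large, then $\mu(G)\le n/4$ by Theorem~\ref{thm:free}(1). By Theorem~\ref{thm:LS}, $G$ is a Cameron group, say of type $(\ell,k,t)$. If $kt=1$, then $nk/\ell=1$, and (2) holds for any $c\le1$. If $kt=2$, then $nk/\ell\le\ell$, and Theorem~\ref{thm:NZ} gives (2) or (3). If $kt\ge3$, then Proposition~\ref{prop:cameron} gives (2).
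\end{proof}

\section{Realizing the bounds}\label{sec:examples}

\begin{prop}
For every type $(\ell,k,t)$ there is a covering $X\to\mP^1$ whose monodromy group is a Cameron group of that type and whose genus is at most $nk/(2\ell)$.
\end{prop}
\begin{proof}
Let $a:=(1,2,\dots,\ell)$ and $b:=(1,2)$, and let $s\in S_t$ be a $t$-cycle. In $S_\ell\wr S_t$, put
\[
\sigma_1:=(a,1,\dots,1)s,\qquad\sigma_2:=(b,1,\dots,1),\qquad\sigma_3:=(\sigma_1\sigma_2)^{-1}.
\]
Since $\sigma_1^t=(a,\dots,a)$, these elements generate $S_\ell\wr C_t$. This group is primitive on $t$-tuples of $k$-subsets \cite[Lemma 2.7A]{DM}. Riemann's existence theorem provides a covering with these branch cycles.

The elements $\sigma_1$ and $\sigma_3$ each contribute at most $n-1$ to the Riemann--Hurwitz formula. The involution $\sigma_2$ contributes $nk(\ell-k)/(\ell(\ell-1))\le nk/\ell$. Hence $2g\le nk/\ell$.
\end{proof}

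So for $kt\ge3$ and $n$ large, the least genus of a covering of type $(\ell,k,t)$ lies between two absolute constant multiples of $nk/\ell$. For $kt=3$ this quantity has order $n^{2/3}$, which shows that the exponent in Theorem~\ref{thm:free}(3) cannot be increased.

Finally, for primes $p\equiv\pm1\pmod7$, the group $\PSL_2(p)$ is generated by elements of orders $2,3,7$ with product $1$ \cite{Mac}. Its action on the projective line over $\mathbb F_p$ gives an indecomposable hyperbolic covering of degree $n=p+1$. As $\E u_i\ge1/\abs{\sigma_i}$, formula \eqref{equ:RH} shows that $g\le n/84+1$. Thus the constant $c$ in Theorem~\ref{thm:main} cannot exceed $1/84$.

\end{document}
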